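\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand\C{{\mathbb C}}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cD{{\mathcal D}}
\newcommand\ri{{\rm i}}
\newcommand\re{{\rm e}}
\newcommand\rd{{\rm d}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\PW}{PW}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Bounded Widom Factors]{On Polynomial Preimages and the Sets with Bounded Widom Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 41A50; Secondary 30C85, 31A15, 37F10, 42C05, 47B36}
\keywords{Chebyshev polynomial, Widom factor, Parreau--Widom set, Jacobi operator, lemniscate, Julia set}

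\begin{abstract}
The Widom factors $W_n(K)$ of a compact set $K\subset\C$ are the norms of its monic Chebyshev polynomials divided by $\cp(K)^n$. Christiansen, Simon and Zinchenko ({\it Invent. Math.} {\bf 208} (2017), 217--245) proved that they are bounded if $K\subset\R$ is regular and the sum $\PW(K)$ of the critical values of its Green function is finite. It has been an open problem whether any other regular subset of $\R$, or any real set of Lebesgue measure zero, has bounded Widom factors. We show that there is no such set. For every regular $K\subset\C$ the lower limit of the Ces\`aro means of $\log W_n(K)$ is at least $\frac12\PW(K)$, and for real $K$ it is at least $\log 2+\frac12\PW(K)$, which is sharp. We prove a corresponding bound for orthogonal polynomials, and determine all non-polar compact subsets of $\R$, regular or not, with bounded Widom factors. The proofs rest on an inequality for polynomial preimages, which also gives growth at an explicit power rate for every disconnected filled Julia set.
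\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

This paper is concerned with the size of the numbers
\begin{equation} \label{eq:W}
W_n(K) := \frac{\|T_n\|_K}{\cp(K)^n}, \quad n=0,1,2,\dots .
\end{equation}
Here $K\subset\C$ is a compact set of positive logarithmic capacity $\cp(K)$, $\|\cdot\|_K$ is the supremum norm on $K$, and $T_n$ is the {\em Chebyshev polynomial} of $K$, the monic polynomial of degree $n$ of least norm. Following \cite{GH} we call \eqref{eq:W} the {\em Widom factors} of $K$. For a finite positive measure $\mu$ on $K$ we define $W_n(\mu)$ in the same way, with the norm of $L^2(\mu)$ in place of $\|\cdot\|_K$. If $\mu$ is a probability measure on the real line, then $W_n(\mu)=a_1\cdots a_n/\cp(K)^n$, where the $a_j$ are the off-diagonal entries of the Jacobi matrix of $\mu$.

It is classical \cite{Fekete,Szego} that $W_n(K)\geq1$ and $W_n(K)^{1/n}\to1$. The sequence is bounded for finite unions of intervals \cite{Widom,Totik}, while on suitable Cantor sets it exceeds any given subexponential sequence \cite{GH}. So one asks which sets have bounded Widom factors.

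Let $g$ be the Green function, with pole at infinity, of the unbounded component $\Omega$ of the complement of $K$. The set $K$ is {\em regular} if $g$ tends to zero at every point of $\partial\Omega$. For such $K$ let
\begin{equation} \label{eq:PW}
\PW(K) := \sum_{c\in\Omega,\ \nabla g(c)=0} g(c)\ \in[0,\infty],
\end{equation}
where, as everywhere below, critical points are repeated according to multiplicity. A regular set with $\PW(K)<\infty$ is a {\em Parreau--Widom set}. Christiansen, Simon and Zinchenko \cite{CSZ} proved that
\begin{equation} \label{eq:CSZ}
W_n(K)\leq 2\re^{\PW(K)}, \quad \mbox{for regular } K\subset\R.
\end{equation}

The converse question is whether a regular set $K\subset\R$ with bounded Widom factors must be a Parreau--Widom set. It is posed in \cite[Section 4]{AGS}, together with the same question for $W_n(\mu_K)$, where $\mu_K$ is the equilibrium measure. It is also raised in the review \cite{CSZrev}, which asks in particular whether a set of Lebesgue measure zero can have bounded Widom factors. The best general result we know is that of Christiansen, Simon, Yuditskii and Zinchenko \cite{CSYZ}. They prove the converse if $K$ has a {\em canonical generator}, meaning that, whenever $K$ is split into finitely many disjoint closed pieces, the $\mu_K$-masses of the pieces are rationally independent. This hypothesis fails as soon as one proper piece has rational mass, and so for all disconnected Julia sets and all symmetric Cantor sets.

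Our use of polynomial preimages was suggested by the work of Chandler-Wilde and Hagger \cite{CWH}, which continues \cite{CWD,Hagger}, on the spectrum of the Feinberg--Zee random hopping matrix. They obtain lower bounds on that spectrum by pulling back the unit disk under polynomials, show that a sparse family of polynomials is enough to recover its whole periodic part, and treat filled Julia sets by following the critical points. We need none of their theorems, but we too pull back disks under polynomials. For a polynomial preimage the Widom factors can be bounded below in terms of the critical values of the polynomial. This bound survives approximation, although preimages of disks have the very rational dependences that \cite{CSYZ} must exclude.

Our main result (Theorem \ref{thm:mean} in Section \ref{sec:lower}) is that, for every regular $K\subset\C$,
\begin{equation} \label{eq:main}
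\liminf_{n\to\infty}\ \frac1n\sum_{k=0}^{n-1}\log W_k(K)\ \geq\ \frac12\PW(K).
\end{equation}
For real $K$ we may add $\log2$ to the right-hand side, and then equality is attained. We also prove a version of \eqref{eq:main} for $W_k(\mu)$, for every $\mu$ with a finite Szeg\H{o} integral.

In Section \ref{sec:bounded} we deduce that the converse to \eqref{eq:CSZ} holds with no arithmetic hypothesis, for Chebyshev and for orthogonal polynomials. We then remove the assumption of regularity and characterise all non-polar compact subsets of $\R$ with bounded Widom factors (Theorem \ref{thm:char}). All of them have positive Lebesgue measure.

In Section \ref{sec:julia} we turn to filled Julia sets, which are their own preimages. No approximation is needed there, and we obtain a rate: if the set is disconnected then $\max_{k<n}W_k$ grows at least like an explicit power of $n$. Section \ref{sec:open} lists some remaining questions.

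\section{Preliminaries and earlier work} \label{sec:pre}

\paragraph{\bf Potential theory.}
The facts in this paragraph and the next can be found in \cite{Ransford}. We regard $\infty$ as a point of $\Omega$, and define $g=g_K$ on the whole plane by
\begin{equation} \label{eq:g}
g(z) := \int\log|z-\zeta|\,\rd\mu_K(\zeta)-\log\cp(K).
\end{equation}
This function is non-negative and subharmonic on $\C$, positive on $\Omega$, and harmonic off
$$
K_*:=\supp\mu_K .
$$
It vanishes on $K$ outside a polar set. The set $K$ is regular if and only if $g=0$ on all of $K$, and then $g$ is continuous. The sets $K$ and $K_*$ have the same capacity, the same equilibrium measure and the same $g$, so that $W_n(K_*)\leq W_n(K)$. If $K\subset\R$ is regular then $K_*=K$. Every polynomial $P$ of degree $n$ satisfies the Bernstein--Walsh inequality
\begin{equation} \label{eq:BW}
|P(z)|\leq\|P\|_K\,\re^{ng(z)},\quad z\in\C.
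\end{equation}
The critical points of $g$ in $\Omega$ are the zeros of the holomorphic function $2\partial g(z)=\int(z-\zeta)^{-1}\rd\mu_K(\zeta)$, and they lie in the convex hull of $K$. So, if $K$ is regular and $s>0$, only finitely many of them have $g(c)>s$. We put
$$
\PW_s(K):=\sum_{c:\ g(c)>s}\big(g(c)-s\big),
$$
and note that $\PW_s(K)\to\PW(K)$ as $s\to0$.

\medskip
\paragraph{\bf Polynomial preimages.}
Let $p$ be monic of degree $d$, let $E$ be compact and non-polar, and put $L:=p^{-1}(E)$. Then
\begin{equation} \label{eq:pull}
\cp(L)^d=\cp(E),\quad g_L=\frac{g_E\circ p}{d},\quad
\int F\,\rd\mu_L=\int\frac1d\sum_{p(z)=y}F(z)\,\rd\mu_E(y),
\end{equation}
where roots are counted with multiplicity. If $E$ is the disk $|y|\leq\rho$, then $\cp(E)=\rho$ and $g_E(y)=\log^+(|y|/\rho)$. In that case $\mu_L$ lives on $\{|p|=\rho\}$ and is harmonic measure at $\infty$ for $\{|p|>\rho\}$. Hence
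\begin{equation} \label{eq:mv}
\int H\,\rd\mu_L=H(\infty)
\end{equation}
for every $H$ harmonic in a neighbourhood of $\{|p|\geq\rho\}\cup\{\infty\}$.

\medskip
\paragraph{\bf Szeg\H{o} integrals.}
Let $K$ be regular and let $\mu$ be a finite positive measure on $K$. Write $w$ for the density, with respect to $\mu_K$, of the absolutely continuous part of $\mu$, and set
$$
S(\mu):=\int\log w\,\rd\mu_K.
$$
Let $\omega_z$ be harmonic measure for $\Omega$ at $z$, so that $\omega_\infty=\mu_K$. If $F\in L^1(\mu_K)$ then $z\mapsto\int F\,\rd\omega_z$ is harmonic in $\Omega$. The inequality \eqref{eq:alpan} in the next lemma is due to Alpan \cite{Alpan}.

\begin{lem} \label{lem:szego}
Suppose that $S(\mu)>-\infty$, and let $u(z):=\int\log w\,\rd\omega_z$. If $P$ has degree $k$, then
\begin{equation} \label{eq:major}
|P(z)|^2\,\re^{u(z)-2kg(z)}\leq H_P(z):=\int|P|^2w\,\rd\omega_z,\quad z\in\Omega.
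\end{equation}
In particular,
\begin{equation} \label{eq:alpan}
2\log W_k(\mu)\geq S(\mu),\quad k=0,1,2,\dots.
\end{equation}
\end{lem}
\begin{proof}
The function $\log|P|-kg$ is subharmonic in $\Omega$, including at $\infty$, and has boundary values $\log|P|$. So it is at most $\int\log|P|\,\rd\omega_z$. The left-hand side of \eqref{eq:major} is therefore at most $\exp\int\log(|P|^2w)\,\rd\omega_z$, and Jensen's inequality gives \eqref{eq:major}. For \eqref{eq:alpan}, take $P$ monic and $z=\infty$.
\end{proof}

\paragraph{\bf Real sets and the known upper bound.}
If $K\subset\R$ then $T_n$ has real coefficients, and \eqref{eq:BW} has the following well-known improvement.

\begin{lem} \label{lem:cosh}
If $K\subset\R$ is regular, then $|T_n(z)|\leq\|T_n\|_K\cosh(ng(z))$ for $z\in\C$.
\end{lem}
\begin{proof}
Let $G$ be the Green function of $[-1,1]$. The function $G(T_n/\|T_n\|_K)$ is continuous and subharmonic, vanishes on $K$, and is at most $n\log|z|+O(1)$ at infinity. By the maximum principle it is at most $ng$. Finally, $|y|\leq\cosh G(y)$, since $y=\cosh(G(y)+\ri\theta)$ for some real $\theta$.
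\end{proof}

We will need \eqref{eq:CSZ} for sets that have extra points outside $K_*$. The proof is that of \cite{CSZ}, with only the last step changed. By a {\em gap} of $K$ we mean a bounded component of $\R\setminus K$.

\begin{prop} \label{prop:upper}
If $K\subset\R$ and $K_*$ is regular, then
$$
W_n(K)\leq2\exp\Big(\PW(K_*)+\sum_{x\in K\setminus K_*}g(x)\Big).
$$
\end{prop}
\begin{proof}
We may assume that $n\geq1$ and that the right-hand side is finite, so that $K\setminus K_*$ is countable. Let $M:=\|T_n\|_K$ and $E_n:=T_n^{-1}([-M,M])\supset K$. By the alternation theorem there are points $x_0<\dots<x_n$ of $K$ with $T_n(x_i)=(-1)^{n-i}M$. So $T_n$ takes each value in $(-M,M)$ exactly once in each interval $(x_{i-1},x_i)$, and nowhere else. By \eqref{eq:pull}, $\cp(E_n)^n=M/2$, and $\mu_{E_n}$ is a measure on $[x_0,x_n]$, without atoms, that gives mass at most $1/n$ to each gap of $K$.

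Since $g_{E_n}=0$ on $K$, Fubini's theorem gives $\int g\,\rd\mu_{E_n}=\log(\cp(E_n)/\cp(K))$. Since also $g=0$ on $K_*$, we obtain
$$
\log\frac{W_n(K)}2=n\int g\,\rd\mu_{E_n}\leq\sum_{I}\sup_Ig,
$$
where $I$ runs over the gaps of $K$. On each gap of $K_*$ the function $g$ is strictly concave and has one critical point, and on the two unbounded components of $\R\setminus K_*$ it is monotone. So $\sup_Ig$ is attained either at a critical point in $I$ or at an endpoint of $I$ that lies in $K\setminus K_*$. Such an endpoint serves only one gap $I$, unless it is itself a critical point, when it serves at most two. The bound follows.
\end{proof}

\section{Lower Bounds from Polynomial Preimages} \label{sec:lower}

We first bound from below the extremal norms on a polynomial preimage. In subsection \ref{subsec:b} we show that preimages of disks reproduce the level sets and the critical values of the Green function of any regular set. The two results are combined in subsection \ref{subsec:c}.

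\subsection{An inequality for preimages} \label{subsec:a}

Comparing a Vandermonde determinant with the norms of monic polynomials is a classical device \cite{Fekete,Szego}. We apply it to the fibres of $p$, where the determinant is a discriminant and so is known exactly.

\begin{prop} \label{prop:key}
Let $p$ be monic of degree $d\geq2$, with critical points $c_1,\dots,c_{d-1}$. Let $E$ be compact and non-polar, let $L:=p^{-1}(E)$, and let $u$ be a continuous real function on $\supp\mu_L$. If $Q_k$ is monic of degree $k$, for $k=0,\dots,d-1$, then
$$
\sum_{k=0}^{d-1}\log\int|Q_k|^2\re^u\,\rd\mu_L\ \geq\ d\int u\,\rd\mu_L+(d-1)\log\cp(E)+\sum_{j=1}^{d-1}g_E(p(c_j)).
$$
\end{prop}
\begin{proof}
Fix $y\in\supp\mu_E$, and let $z_1,\dots,z_d$ be the roots of $p(z)=y$. Since $p'(z)=d\prod_j(z-c_j)$,
$$
\prod_{i<l}|z_i-z_l|^2=\prod_{i=1}^d|p'(z_i)|=d^d\prod_{j=1}^{d-1}\prod_{i=1}^d|c_j-z_i|=d^d\prod_{j=1}^{d-1}|p(c_j)-y|.
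$$
As the $Q_k$ are monic, the $d\times d$ matrix $(Q_k(z_i))$ has the same determinant as the Vandermonde matrix $(z_i^k)$. Multiply row $i$ by $\re^{u(z_i)/2}$ and apply Hadamard's inequality to the columns. After division by $d^d$ this gives
$$
\prod_{k=0}^{d-1}\Big(\frac1d\sum_{i=1}^d|Q_k(z_i)|^2\re^{u(z_i)}\Big)\ \geq\ \exp\Big(\sum_{i=1}^du(z_i)\Big)\prod_{j=1}^{d-1}|p(c_j)-y|.
$$
Take logarithms and integrate with respect to $\mu_E(\rd y)$. On the left use Jensen's inequality and \eqref{eq:pull}. On the right use \eqref{eq:pull} and the definition \eqref{eq:g} of $g_E$.
\end{proof}

Taking $u=0$ and using \eqref{eq:pull}, we obtain the following.

\begin{cor} \label{cor:key}
With $p$ and $L$ as in Proposition \ref{prop:key},
$$
\frac1d\sum_{k=0}^{d-1}\log W_k(\mu_L)\ \geq\ \frac12\sum_{p'(c)=0}g_L(c).
$$
\end{cor}

\subsection{Recovering a regular set from preimages of disks} \label{subsec:b}

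Proposition \ref{prop:key} involves polynomials of all degrees below $d$. An error $\epsilon$ in the Green function therefore costs a factor as large as $\re^{d\epsilon}$, and we need an approximation that is accurate to a small multiple of $1/d$. This is possible for suitably chosen $d$. The construction is that of the generalised Faber polynomials used by Widom \cite{Widom}. We call an infinite set $\cD\subset\N$ {\em relatively dense} if the differences of its consecutive elements are bounded.

\begin{prop} \label{prop:approx}
Let $K\subset\C$ be regular, and let $s,\delta>0$. There is a relatively dense set $\cD\subset\N$ such that, for each $d\in\cD$, some monic polynomial $p$ of degree $d$ has the following properties, where $\rho:=(\re^s\cp(K))^d$:

(i) $\{|p|\geq\rho\}\subset\Omega$, and $g\leq s+\delta/d$ on $\{|p|=\rho\}$;

(ii) $\displaystyle\sum_{p'(c)=0}\log^+\frac{|p(c)|}\rho\ \geq\ d\,\big(\PW_s(K)-\delta\big)$.
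\end{prop}
\begin{proof}
Write $C:=\cp(K)$. Choose $0<t<t'<s$ such that $t$ is not a critical value of $g$. The set $\{g=t\}$ consists of finitely many disjoint analytic Jordan curves $\gamma_1,\dots,\gamma_m$. By the maximum principle none of them encloses another, and $\{g>t\}$ is their common exterior. Choose a point $b_i$ inside $\gamma_i$, and let $\alpha_i$ be the $\mu_K$-mass inside $\gamma_i$, so that $\sum_i\alpha_i=1$.

Let $0<\eta<1/(2m)$, and let $\cD$ be the set of $d\in\N$ for which we can write
$$
d\alpha_i=d_i+\epsilon_i,\quad d_i\in\Z,\quad|\epsilon_i|<\eta,\qquad i=1,\dots,m.
$$
This set is relatively dense, because every rotation of a torus is uniformly recurrent. For $d\in\cD$ the sum $\sum_i\epsilon_i$ is an integer of modulus less than one, so it is zero. Consequently
$$
\Big|\sum_i\epsilon_i\log|z-b_i|\Big|\leq A\eta\quad\mbox{on }\{g\geq t\},
$$
with $A$ independent of $d$ and $\eta$. We fix $\eta$ so small that $A\eta\leq\delta/2$.

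The function
$$
\psi(z):=d\int\frac{\rd\mu_K(\zeta)}{z-\zeta}-\sum_i\frac{\epsilon_i}{z-b_i}
$$
has integral $2\pi\ri d_i$ around $\gamma_i$, and equals $d/z+O(z^{-2})$ at infinity. So there is a single-valued holomorphic function $\Phi$, on a neighbourhood of $\{g\geq t\}$ in $\C$, with $\Phi'/\Phi=\psi$ and $\Phi(z)=z^d(1+O(1/z))$. It satisfies
$$
\log|\Phi(z)|=d\,(g(z)+\log C)-\sum_i\epsilon_i\log|z-b_i|.
$$
Let $p$ be the polynomial part of $\Phi$ at infinity. By Cauchy's formula,
$$
p(z)-\Phi(z)=\frac1{2\pi\ri}\sum_i\oint_{\gamma_i}\frac{\Phi(\zeta)}{\zeta-z}\,\rd\zeta,\quad\mbox{if } g(z)>t.
$$
Uniformly on $\{g\geq t'\}$, the right-hand side is $O((C\re^t)^d)$, while $|\Phi|\geq\re^{-\delta}(C\re^{t'})^d$. Thus, for all large $d\in\cD$,
\begin{equation} \label{eq:close}
\big|\log|p|-d\,(g+\log C)\big|\leq\delta\quad\mbox{on }\{g\geq t'\}.
\end{equation}

For large $d$ it follows that $|p|<\rho$ on $\{g=t'\}$, and hence on $\{g\leq t'\}$ by the maximum principle. So $\{|p|\geq\rho\}\subset\{g>t'\}$, and (i) follows from \eqref{eq:close}.

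By \eqref{eq:close}, the harmonic functions $d^{-1}\log|p|$ converge uniformly on $\{g>t'\}$ to $g+\log C$, as $d\to\infty$ in $\cD$. So $p'/(dp)\to2\partial g$ locally uniformly there. Let $c$ be one of the finitely many critical points of $g$ with $g(c)>s$, of multiplicity $r$, say. By Hurwitz's theorem $r$ critical points $c'$ of $p$ converge to $c$, and by \eqref{eq:close} each satisfies $d^{-1}\log(|p(c')|/\rho)\to g(c)-s$. The other critical points of $p$ contribute non-negative terms to the sum in (ii). So (ii) holds for large $d$, and it remains to discard finitely many elements of $\cD$.
\end{proof}

\subsection{The mean of the Widom factors} \label{subsec:c}

\begin{thm} \label{thm:mean}
Let $K\subset\C$ be compact and regular. Then \eqref{eq:main} holds. More generally, if $\mu$ is a finite positive measure on $K$ with $S(\mu)>-\infty$, then
\begin{equation} \label{eq:meanmu}
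\liminf_{n\to\infty}\ \frac1n\sum_{k=0}^{n-1}\log W_k(\mu)\ \geq\ \frac12\big(\PW(K)+S(\mu)\big).
\end{equation}
If $K\subset\R$, then
\begin{equation} \label{eq:meanreal}
\liminf_{n\to\infty}\ \frac1n\sum_{k=0}^{n-1}\log W_k(K)\ \geq\ \log2+\frac12\PW(K).
\end{equation}
\end{thm}
\begin{proof}
Fix $s,\delta>0$, and take $d\in\cD$, $p$ and $\rho$ from Proposition \ref{prop:approx}. Let $L:=\{|p|\leq\rho\}$. Note that
$$
(d-1)\log\rho=\sum_{k=0}^{d-1}2k\,\big(s+\log\cp(K)\big).
$$
So Proposition \ref{prop:key}, with $E$ the disk of radius $\rho$, and Proposition \ref{prop:approx}(ii) give
\begin{equation} \label{eq:both}
\sum_{k=0}^{d-1}\log\frac{\int|Q_k|^2\re^u\,\rd\mu_L}{(\re^s\cp(K))^{2k}}\ \geq\ d\Big(\int u\,\rd\mu_L+\PW_s(K)-\delta\Big),
\end{equation}
for all monic $Q_k$ of degree $k$ and all continuous $u$.

To prove \eqref{eq:meanmu}, let $Q_k$ be the monic orthogonal polynomials of $\mu$, and take $u$ from Lemma \ref{lem:szego}. By Proposition \ref{prop:approx}(i) we may apply \eqref{eq:mv} to any function harmonic in $\Omega$. Thus $\int u\,\rd\mu_L=S(\mu)$. Moreover $kg\leq ks+\delta$ on $\supp\mu_L$ for $k<d$, so that \eqref{eq:major} and \eqref{eq:mv} yield
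$$
\int|Q_k|^2\re^u\,\rd\mu_L\leq\re^{2ks+2\delta}\int H_{Q_k}\,\rd\mu_L=\re^{2ks+2\delta}H_{Q_k}(\infty)\leq\re^{2ks+2\delta}\int|Q_k|^2\,\rd\mu.
$$
Inserting this in \eqref{eq:both},
$$
\sum_{k=0}^{d-1}\big(2\log W_k(\mu)-S(\mu)\big)\ \geq\ d\,\big(\PW_s(K)-3\delta\big),\quad d\in\cD.
$$
By \eqref{eq:alpan} the terms of this sum are non-negative. Every large $n$ exceeds some $d\in\cD$ by a bounded amount, so the lower limit of their averages over $k<n$ is at least $\PW_s(K)-3\delta$. Letting $\delta\to0$ and then $s\to0$ gives \eqref{eq:meanmu}. This implies \eqref{eq:main}, since $S(\mu_K)=0$ and $W_k(\mu_K)\leq W_k(K)$.

If $K\subset\R$, use \eqref{eq:both} with $u=0$ and $Q_k=T_k$. By Lemma \ref{lem:cosh}, for $k<d$,
$$
|T_k|\leq\|T_k\|_K\cosh(ks+\delta)\leq\tfrac12\|T_k\|_K\,\re^{ks+\delta}\big(1+\re^{-2ks}\big)\quad\mbox{on }\supp\mu_L.
$$
Therefore
$$
\sum_{k=0}^{d-1}\log W_k(K)\ \geq\ d\Big(\log2+\frac{\PW_s(K)-3\delta}2\Big)-\sum_{k=0}^\infty\re^{-2ks}.
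$$
The last sum does not depend on $d$, and $\log W_k(K)\geq0$, so we obtain \eqref{eq:meanreal} as before.
\end{proof}

\begin{rem} \label{rem:sharp}
Equality holds in \eqref{eq:meanreal} for $K=[-b,-a]\cup[a,b]$, whenever $0<a<b$. This set is the preimage of $[a^2,b^2]$ under $z^2$, so $W_k(K)\leq2$ for even $k$, while $W_k(K)\leq2\re^{\PW(K)}$ for odd $k$ by \eqref{eq:CSZ}. As $\PW(K)$ takes every positive value in this family, neither constant in \eqref{eq:meanreal} can be increased.
\end{rem}

\begin{rem}
For finitely many intervals, Widom's asymptotics \cite{Widom} for $W_k(\mu)^2$ can be expressed by quotients of theta functions whose product over $k$ telescopes. This suggested the form of Theorem \ref{thm:mean}, but is not used in its proof.
\end{rem}

\section{The sets with bounded Widom factors} \label{sec:bounded}

For regular real sets, \eqref{eq:CSZ} and Theorem \ref{thm:mean} together give
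\begin{equation} \label{eq:two}
2\re^{\PW(K)/2}\ \leq\ \limsup_{n\to\infty}W_n(K)\ \leq\ 2\re^{\PW(K)}.
\end{equation}
They also answer both questions of \cite[Section 4]{AGS} recalled in the introduction.

\begin{cor} \label{cor:regular}
For a regular compact set $K\subset\R$ the following are equivalent:

(a) $K$ is a Parreau--Widom set;

(b) $W_n(K)$ is bounded;

(c) $W_n(\mu_K)$ is bounded;

(d) $W_n(\mu)$ is bounded for some finite positive measure $\mu$ on $K$ with $S(\mu)>-\infty$.

\noindent For regular $K\subset\C$, each of (b), (c) and (d) implies (a).
\end{cor}
\begin{proof}
Clearly (b) implies (c), and (c) implies (d). By \eqref{eq:meanmu}, (d) implies (a). For real sets (a) implies (b), by \eqref{eq:CSZ}.
\end{proof}

A non-polar set of measure zero need not be regular, so more is required to settle the question about such sets. We will show that an irregular point of $K_*$ makes the Widom factors unbounded. The reason is that each well separated piece of $K$ must receive a whole number of zeros of $T_n$, and the rounding has a cost. The next lemma, a local form of Jensen's formula, measures this cost.

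\begin{lem} \label{lem:round}
Let $K\subset\C$ be compact and non-polar, and let $\tau>0$. Suppose that $U_1,\dots,U_r$ are disjoint bounded open sets whose boundaries lie in $\{g\geq\tau\}\setminus K_*$. Then
$$
\log W_n(K)\ \geq\ \frac\tau2\sum_{j=1}^r\dist\big(n\mu_K(U_j),\Z\big).
$$
\end{lem}
\begin{proof}
For $\sigma\geq0$ let $g_\sigma:=\max(g,\sigma)$ and $\nu_\sigma:=(2\pi)^{-1}\Delta g_\sigma$. Then $\nu_0=\mu_K$, and $\nu_\sigma$ is a compactly supported probability measure with
\begin{equation} \label{eq:nus}
\int\log|z-\zeta|\,\rd\nu_\sigma(\zeta)=g_\sigma(z)+\log\cp(K),\quad z\in\C.
\end{equation}
This potential is bounded below, so $\nu_\sigma$ gives no mass to the polar set $\{g>\sigma\}\cap K_*$. Nor does it give mass to the open set $\{g>\sigma\}\setminus K_*$, where $g_\sigma$ is harmonic. Thus $g\leq\sigma$ holds $\nu_\sigma$-almost everywhere. By \eqref{eq:BW}, for every Borel set $U$,
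$$
M_U(\sigma):=\int_U\big(\log\|T_n\|_K+n\sigma-\log|T_n|\big)\,\rd\nu_\sigma\ \geq\ 0.
$$
Applying \eqref{eq:nus} at each zero of $T_n$, and using $g_\sigma\geq\sigma$, we see that
\begin{equation} \label{eq:total}
\sum_{j=1}^rM_{U_j}(\sigma)\leq M_\C(\sigma)\leq\log W_n(K).
\end{equation}

Now let $U$ be one of the $U_j$, and let $0\leq\sigma<\sigma'<\tau$. Near $\partial U$ the function $g$ is harmonic and exceeds $\sigma'$, so $g_{\sigma'}-g_\sigma$ vanishes there. Let $\varphi$ equal $g_{\sigma'}-g_\sigma$ in $U$ and zero elsewhere. By \eqref{eq:nus}, $\varphi$ differs from the logarithmic potential of $(\nu_{\sigma'}-\nu_\sigma)|_U$ by a function harmonic in $\C$. This difference is $O(\log|z|)$ at infinity, and so is constant. As $\varphi$ has compact support, it follows that $\nu_{\sigma'}(U)=\nu_\sigma(U)$ and that the constant is zero. Hence $\nu_\sigma(U)=\mu_K(U)$ for all $\sigma<\tau$, and
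$$
\int_U\log|T_n|\,\rd(\nu_{\sigma'}-\nu_\sigma)=\sum_{T_n(a)=0}\varphi(a)=\int_\sigma^{\sigma'}N(t)\,\rd t,
$$
where $N(t)$ is the number of zeros $a\in U$ of $T_n$ with $g(a)<t$. Therefore
$$
M_U(\sigma')-M_U(\sigma)=\int_\sigma^{\sigma'}\big(n\mu_K(U)-N(t)\big)\,\rd t.
$$
The integrand is non-increasing, and its modulus is at least $\beta:=\dist(n\mu_K(U),\Z)$. So either it is at least $\beta$ throughout $(0,\tau/2)$, or it is at most $-\beta$ throughout $(\tau/2,\tau)$. Since $M_U\geq0$, in both cases $M_U(\tau/2)\geq\beta\tau/2$. Now use \eqref{eq:total} with $\sigma=\tau/2$.
\end{proof}

\begin{prop} \label{prop:irreg}
If $K\subset\C$ is compact and non-polar and $K_*$ is not regular, then $n^{-1}\sum_{k<n}\log W_k(K)\to\infty$.
\end{prop}
\begin{proof}
Choose $z_0\in K_*$ with $g(z_0)>0$, and let $\tau:=g(z_0)/2$. As $g$ is subharmonic, the open set $F:=\{g<\tau\}$ is thin at $z_0$. By a standard consequence of Wiener's criterion \cite[Section 5.4]{Ransford}, the radii $R\in(0,1)$ for which the circle $|z-z_0|=R$ meets $F$ form a set of finite measure with respect to $\rd R/R$. The compact set $K_*\setminus F$ is polar, so the radii of the circles that meet it form a null set. Thus arbitrarily small circles about $z_0$ lie in $\{g\geq\tau\}\setminus K_*$.

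Since $z_0\in\supp\mu_K$ and $\mu_K(\{z_0\})=0$, we can choose such circles so that they bound infinitely many disjoint annuli $U_1,U_2,\dots$ with $0<\mu_K(U_j)<1$. Now $\dist(x,\Z)\geq\pi^{-1}\sin^2\pi x$, and for $\alpha\notin\Z$ the averages of $\sin^2\pi k\alpha$ over $k<n$ tend to $1/2$. By Lemma \ref{lem:round}, the lower limit of $n^{-1}\sum_{k<n}\log W_k(K)$ is at least $\tau r/(4\pi)$, for every $r\in\N$.
\end{proof}

It remains to account for the points of $K$ outside $K_*$.

\begin{lem} \label{lem:points}
If $K\subset\R$ is compact and non-polar and $W_n(K)\leq M$ for all $n$, then $\sum_{x\in K\setminus K_*}g(x)\leq\log M$.
\end{lem}
\begin{proof}
Let $\Omega_*$ be the complement of $K_*$ in the Riemann sphere, a domain on which $g>0$. The function $h_n:=\log\|T_n\|_K+ng-\log|T_n|$ is non-negative and superharmonic in $\Omega_*$, and $h_n(\infty)=\log W_n(K)$. Let $x\in K\setminus K_*$, so that $h_n(x)\geq ng(x)$, and let $R$ be so small that the disk $|z-x|\leq2R$ lies in $\Omega_*$.

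If $T_n$ has no zero in this disk, then Harnack's inequality gives $h_n\geq ng(x)/3$ on $|z-x|\leq R$. The minimum principle then gives $h_n(\infty)\geq\theta ng(x)/3$. Here $\theta>0$ is the harmonic measure at $\infty$ of the circle $|z-x|=R$, in the part of $\Omega_*$ outside that circle. This is impossible for large $n$. So every $x\in K\setminus K_*$ is the limit of a sequence of zeros, one from each $T_n$. On the other hand, by \eqref{eq:g},
$$
\sum_{T_n(a)=0}g(a)=\int\log|T_n|\,\rd\mu_K-n\log\cp(K)\leq\log M.
$$
Letting $n\to\infty$, we see that the sum of $g$ over any finite subset of $K\setminus K_*$ is at most $\log M$.
\end{proof}

We can now describe all the real sets with bounded Widom factors.

\begin{thm} \label{thm:char}
Let $K\subset\R$ be compact and non-polar. The sequence $W_n(K)$ is bounded if and only if $K_*=\supp\mu_K$ is a Parreau--Widom set and
$$
\sum_{x\in K\setminus K_*}g(x)<\infty.
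$$
If $K$ has Lebesgue measure zero, then $n^{-1}\sum_{k<n}\log W_k(K)\to\infty$.
\end{thm}
\begin{proof}
The two conditions are sufficient, by Proposition \ref{prop:upper}. Suppose that $K_*$ is not a Parreau--Widom set. Then the averages of $\log W_k(K)$ tend to infinity: by Proposition \ref{prop:irreg} if $K_*$ is irregular, and by \eqref{eq:main} and $W_k(K)\geq W_k(K_*)$ otherwise. So the first condition is necessary, and the second is necessary by Lemma \ref{lem:points}. The last statement follows, because every Parreau--Widom subset of $\R$ has positive Lebesgue measure (see, e.g., \cite{Christiansen}).
\end{proof}

\section{Widom factors of filled Julia sets} \label{sec:julia}

Let $f$ be a monic polynomial of degree $d\geq2$, let $f^m$ denote its $m$th iterate, and let $K=K(f)$ be its filled Julia set, the set of points with bounded orbit. We use the following standard facts \cite{CG,Ransford}. The set $K$ is regular, has capacity one, and satisfies $f^{-1}(K)=K$. Its Green function is $g=\lim_md^{-m}\log^+|f^m|$, so that $g\circ f=dg$. Finally, $K$ is disconnected exactly when some critical point has an unbounded orbit, that is, when
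$$
\kappa(f):=\frac1{2\log d}\sum_{f'(c)=0}g(c)
$$
is positive.

It was shown in \cite[Section 4]{AGS} that $W_n(\mu_K)$ is unbounded for $f(z)=z^2-\lambda$ with $\lambda>2$, and a family of real cubics is also discussed there. The Parreau--Widom sum in polynomial dynamics is the subject of the recent preprint \cite{Bayraktar}. The following result applies to every polynomial, since an affine conjugation makes it monic and leaves the Widom factors unchanged.

\begin{thm} \label{thm:julia}
Let $K=K(f)$ and $\kappa=\kappa(f)$. Then, for every $n\in\N$,
$$
\max_{k<n}W_k(K)\ \geq\ \max_{k<n}W_k(\mu_K)\ \geq\ (n/d)^\kappa.
$$
If $f^{-1}(I)\subset I$ for some non-degenerate compact interval $I\subset\R$, then also $W_n(K)\leq2\cp(I)\,(dn)^{2\kappa}$.
\end{thm}
\begin{proof}
Let $m\geq1$ and $N:=d^m$. By the chain rule, the critical points of $f^m$ are the points of $(f^i)^{-1}(c)$, where $0\leq i<m$ and $f'(c)=0$. For given $i$ and $c$ there are $d^i$ of these, and at each of them $g$ equals $d^{-i}g(c)$. Hence
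\begin{equation} \label{eq:crit}
\sum_{(f^m)'(z)=0}g(z)=m\sum_{f'(c)=0}g(c)=2\kappa\log N.
\end{equation}
Apply Corollary \ref{cor:key} with $p=f^m$ and $E=L=K$. It shows that the geometric mean of $W_0(\mu_K),\dots,W_{N-1}(\mu_K)$ is at least $N^\kappa$, and this is trivially true for $N=1$ as well. Choosing $N\leq n<dN$ gives the lower bound.

If $f^{-1}(I)\subset I$, then the Julia set $\partial K$ lies in $I$, and so $K\subset L:=(f^m)^{-1}(I)\subset\R$. By \eqref{eq:pull}, $L$ is regular, $\cp(L)^N=\cp(I)\geq1$, and the critical points of $g_L$ are among those of $f^m$. As $g_L\leq g$, \eqref{eq:crit} gives $\PW(L)\leq2\kappa\log N$. Choosing $n\leq N<dn$ and applying \eqref{eq:CSZ} to $L$, we get
$$
W_n(K)\leq W_n(L)\cp(L)^n\leq2N^{2\kappa}\cp(I)\leq2\cp(I)\,(dn)^{2\kappa}.
$$
(If $n=1$ we take $N=1$ and $L=I$.)
\end{proof}

For an illustration, take $f(z)=z^4+2z^2$, whose filled Julia set is shown in \cite{CWH} to lie in the spectrum of the Feinberg--Zee matrix. The critical point $0$ is fixed, and the other two follow the orbit $\pm\ri\mapsto-1\mapsto3$. Since $f(x)\geq x^4$ for real $x$, we have $g(3)\geq\log3$, and so $g(\pm\ri)\geq(\log3)/16$. Thus $\kappa(f)\geq(\log3)/(16\log4)>0.049$.

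\section{Open Problems} \label{sec:open}

Theorem \ref{thm:char} decides boundedness on the real line, but our arguments leave several quantitative questions unanswered.

\begin{enumerate}
\item By Remark \ref{rem:sharp} the factor $\frac12$ is optimal for the mean. Is it optimal in the lower bound of \eqref{eq:two}, for sets with $\PW(K)$ large?
\item For regular $K\subset\R$, do the averages of $\log W_k(\mu_K)$ always converge to $\frac12(\log2+\PW(K))$?
\item For real Julia sets, Theorem \ref{thm:julia} places the growth exponent of $\max_{k<n}W_k(K)$ between $\kappa$ and $2\kappa$. What is its value?
\item Does Proposition \ref{prop:irreg} remain true with $W_k(\mu_K)$ in place of $W_k(K)$?
\end{enumerate}

In the plane we have shown that bounded Widom factors force $K_*$ to be a Parreau--Widom set. Our method gives only lower bounds there, and says nothing about the opposite implication.

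\begin{thebibliography}{99}

\bibitem{Alpan} G.~Alpan, \textit{Szeg\H{o}'s condition on compact subsets of $\C$.} J. Approx. Theory \textbf{245} (2019), 130--136.

\bibitem{AGS} G.~Alpan, A.~Goncharov and A.~N.~\c{S}im\c{s}ek, \textit{Asymptotic properties of Jacobi matrices for a family of fractal measures.} Exp. Math. \textbf{27} (2018), 10--21; arXiv:1603.02312.

\bibitem{Bayraktar} T.~Bayraktar, \textit{The Parreau--Widom constant and critical escape in polynomial dynamics.} Preprint, arXiv:2612.01919 (2026).

\bibitem{CG} L.~Carleson and T.~W.~Gamelin, \textit{Complex Dynamics.} Springer, 1993.

\bibitem{CWD} S.~N.~Chandler-Wilde and E.~B.~Davies, \textit{Spectrum of a Feinberg--Zee random hopping matrix.} J. Spectr. Theory \textbf{2} (2012), 147--179.

\bibitem{CWH} S.~N.~Chandler-Wilde and R.~Hagger, \textit{On symmetries of the Feinberg--Zee random hopping matrix.} arXiv:1509.00791 (2015).

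\bibitem{Christiansen} J.~S.~Christiansen, \textit{Szeg\H{o}'s theorem on Parreau--Widom sets.} Adv. Math. \textbf{229} (2012), 1180--1204.

\bibitem{CSYZ} J.~S.~Christiansen, B.~Simon, P.~Yuditskii and M.~Zinchenko, \textit{Asymptotics of Chebyshev polynomials, II: DCT subsets of $\R$.} Duke Math. J. \textbf{168} (2019), 325--349.

\bibitem{CSZ} J.~S.~Christiansen, B.~Simon and M.~Zinchenko, \textit{Asymptotics of Chebyshev polynomials, I: subsets of $\R$.} Invent. Math. \textbf{208} (2017), 217--245.

\bibitem{CSZrev} J.~S.~Christiansen, B.~Simon and M.~Zinchenko, \textit{Widom factors and Szeg\H{o}--Widom asymptotics, a review.} In: Toeplitz Operators and Random Matrices, Oper. Theory Adv. Appl. \textbf{289}, Birkh\"auser, 2022.

\bibitem{Fekete} M.~Fekete, \textit{\"Uber die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten.} Math. Z. \textbf{17} (1923), 228--249.

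\bibitem{GH} A.~Goncharov and B.~Hatino\u{g}lu, \textit{Widom factors.} Potential Anal. \textbf{42} (2015), 671--680.

\bibitem{Hagger} R.~Hagger, \textit{Symmetries of the Feinberg--Zee random hopping matrix.} Random Matrices Theory Appl. \textbf{4} (2015), 1550016.

\bibitem{Ransford} T.~Ransford, \textit{Potential Theory in the Complex Plane.} Cambridge University Press, 1995.

\bibitem{Szego} G.~Szeg\H{o}, \textit{Bemerkungen zu einer Arbeit von Herrn M.~Fekete.} Math. Z. \textbf{21} (1924), 203--208.

\bibitem{Totik} V.~Totik, \textit{Chebyshev constants and the inheritance problem.} J. Approx. Theory \textbf{160} (2009), 187--201.

\bibitem{Widom} H.~Widom, \textit{Extremal polynomials associated with a system of curves in the complex plane.} Adv. Math. \textbf{3} (1969), 127--232.

\end{thebibliography}

\end{document}
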